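\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}

\title{Uniqueness and Regularity for Weak Solutions\\ of the $n$-Harmonic Map Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge3$. We prove that a weak solution of the $n$-harmonic map flow from a closed $n$-manifold into an arbitrary closed manifold is determined by its initial value and is regular outside finitely many times, provided that the upward jumps of its energy are smaller than the least energy $E_*$ of a non-constant $n$-harmonic sphere. This extends the theorems of Freire and Rupflin from surfaces to all dimensions. The threshold is sharp: for the target $S^n$ we show that $E_*$ is the energy of the identity, and we construct a second solution starting from the identity whose energy jumps by $E_*$. The elliptic input is a decay estimate for $W^{1,n}$-maps whose $n$-tension field is merely integrable. It uses a gauge obtained by parallel transport along necks.
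\end{abstract}

\section{Introduction}

On a closed surface the harmonic map flow has a canonical solution for all initial data of finite energy. Struwe \cite{Struwe} constructed a global weak solution with finitely many singularities. Freire \cite{Freire}, following a small-energy result of Rivi\`ere \cite{RiviereThesis}, showed that it is the only weak solution with non-increasing energy. Some such restriction is needed, because a harmonic sphere can emerge from a point \cite{BDV,Topping}. Topping conjectured that uniqueness persists as long as the upward jumps of the energy are too small to create a sphere. Rupflin \cite{Rupflin} proved this when the energy has locally bounded variation.

Now let $n\ge3$, let $M$ be a closed Riemannian $n$-manifold and let $N\subset\R^m$ be a closed submanifold, both smooth. The gradient flow of the conformally invariant energy $E(u)=\frac1n\int_M|\nabla u|^n$ is
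\begin{equation}\label{eq:flow}
\partial_tu=\tau(u),\qquad
\tau(u)=\Div\bigl(|\nabla u|^{n-2}\nabla u\bigr)+\Omega\cdot|\nabla u|^{n-2}\nabla u,\qquad \Omega=u^*\omega .
\end{equation}
Here $\omega=\Pi\,d\Pi-d\Pi\,\Pi$, where $\Pi(y)$ is the orthogonal projection onto $T_yN$. We extend $\omega$ to a smooth, compactly supported $so(m)$-valued one-form on $\R^m$. The first term of the $n$-tension field $\tau(u)$ will be denoted by $\Delta_nu$. The second is the usual second fundamental form term, and it is normal to $N$.

A \emph{weak solution} is a distributional solution of \eqref{eq:flow} with
\[
u\in L^\infty(0,T;W^{1,n}(M,N)),\qquad \partial_tu\in L^2(M\times(0,T))\qquad\text{for all }T<\infty .
\]
We always use the representative which is continuous in $L^2$, and hence weakly continuous in $W^{1,n}$.

Hungerb\"uhler \cite{Hung} constructed a weak solution for every initial value in $W^{1,n}(M,N)$. It is restarted at finitely many times, satisfies the energy inequality from each starting time, and has H\"older continuous gradient in between. Singularities do occur \cite{CCCL}. He proved uniqueness among solutions with bounded gradient, which leaves the following question.

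\begin{question}\label{q}
Is a weak solution of \eqref{eq:flow} with non-increasing energy determined by its initial value? Is it regular outside finitely many times?
\end{question}

Freire's proof rests on the method behind H\'elein's regularity theorem \cite{Helein}, which Rivi\`ere \cite{Riviere2007} later explained by the antisymmetry of $\Omega$. For $n\ge3$, Question \ref{q} contains the regularity problem for weakly $n$-harmonic maps \cite{SS}. In the literature this problem is solved for symmetric targets \cite{MouYang,Strzelecki,ToroWang}, or under additional integrability or differentiability assumptions \cite{MS1,MPS}. Schlagenhauf \cite{Schlagenhauf} and Martino and Schikorra \cite{MS2} recently showed that antisymmetry cannot suffice: an $n$-Laplace system with an antisymmetric potential in $L^n$ may have discontinuous solutions. The flow presents a second difficulty. The equation is degenerate, so Struwe's uniqueness argument for solutions with $\nabla u\in L^4$ does not carry over to the corresponding class $\nabla u\in L^{2n}$.

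We answer Question \ref{q} affirmatively, with the threshold proposed by Topping. Set
\[
E_*=\inf\{E(u):\ u\in W^{1,n}(S^n,N)\text{ is non-constant and }\tau(u)=0\},\qquad\inf\emptyset=\infty .
\]
We will see that $E_*>0$.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $u_0\in W^{1,n}(M,N)$. Hungerb\"uhler's solution is the only weak solution of \eqref{eq:flow} with $u(0)=u_0$ and
\begin{equation}\label{eq:J}
\limsup_{s\searrow t}E(u(s))<E(u(t))+E_*\qquad\text{for all }t\ge0 .
\end{equation}
Its energy is non-increasing. There are at most $E(u_0)/E_*$ times $T_i$, at each of which the energy drops by at least $E_*$, such that $\nabla u$ is locally bounded on $M\times((0,\infty)\setminus\{T_i\})$.
\end{theorem}

If $N$ carries no non-constant $n$-harmonic sphere, then \eqref{eq:J} is void. In that case all weak solutions are unique and regular. In general the strict inequality cannot be relaxed.

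\begin{theorem}\label{thm:sharp}
Let $n\ge3$.
\begin{enumerate}
\item[(a)] If the sectional curvature of $N$ is at most $1$, then $E_*\ge E(\mathrm{id}_{S^n})=n^{n/2-1}|S^n|$. In particular, equality holds for $N=S^n$.
\item[(b)] For $M=N=S^n$ there is a weak solution with $u(0)=\mathrm{id}$ and $u(t)\ne\mathrm{id}$ for $0<t\le1$, whose energy is at most $E(\mathrm{id})+E_*$ and is non-increasing on $(0,\infty)$.
\end{enumerate}
\end{theorem}

The time slices of a weak solution are controlled by the following estimate on the unit ball $B^n$.

\begin{theorem}\label{thm:elliptic}
Let $n\ge3$. There are $\eps_0,\beta\in(0,1)$ and $C$, depending only on $n$ and $N$, with the following property. Let $g$ be a metric on $B^n$ with $\|g-g_{\mathrm{eucl}}\|_{C^1}\le\eps_0$, and let $u\in W^{1,n}(B^n,N)$ satisfy $\|\nabla u\|_{L^n}^{n-1}+\|\tau(u)\|_{L^1}\le\eps_0$. Then for $|x|\le\frac12$ and $0<r\le\frac12$,
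\[
\frac1r\int_{B(x,r)}|\nabla u|^{n-1}\le C\sup_{\rho\ge r}\Bigl(\frac r\rho\Bigr)^\beta\int_{B(x,\rho)\cap B^n}|\tau(u)|+Cr^\beta\|\nabla u\|_{L^n}^{n-1}.
\]
\end{theorem}

\begin{remark}\label{rem:cont}
The hypotheses hold on small balls after rescaling. By Morrey's lemma, every $u\in W^{1,n}(M,N)$ with $\tau(u)\in L^2$ is therefore H\"older continuous. This includes weakly $n$-harmonic maps. Applied on large balls of $\R^n$, the estimate shows that $E_*>0$.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} bounds the number of singular times. We do not decide whether there are only finitely many singular points at such a time; see \cite{Hong} for this question.
\end{remark}

\noindent\textbf{Discussion.}
The map in \cite{Schlagenhauf} winds ever more slowly along a long neck. Its potential acts linearly on a small angular derivative, and this lets the flux through the neck decay to zero. When $\Omega=u^*\omega$, angular derivatives enter the nonlinearity only quadratically. Up to a higher-order error, the flux is then merely rotated along a neck. A general weak solution may have necks branching off at a dense set of points. We cut out these branches, undo the rotation on the remaining necks by an orthogonal gauge, and repeat inside the branches. The gauge preserves the length of test functions exactly, so the errors can be summed over all generations. This gives Theorem \ref{thm:elliptic}.

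A blow-up argument then shows that \eqref{eq:J} forces $\nabla u\in L^{2n}$ for a short time. A De Giorgi iteration, which only sees the region where the equation is non-degenerate, improves this to $\|\nabla u(t)\|_{L^\infty}^n=o(1/t)$. This bound need not be integrable. It still gives uniqueness, because two solutions separate in $L^2$ at most like $\sqrt t$.

\medskip
\noindent\textbf{AI Usage.}
The results and the text were produced by an AI model.

\section{The Elliptic Estimate}

In this section constants depend only on $n$ and $N$, unless indicated by a subscript. Balls and gradients are Euclidean, and $u_B$ is the mean of $u$ over $B$. Put
\[
\sigma^\alpha=\sqrt{\det g}\,|\nabla u|_g^{n-2}g^{\alpha\gamma}\partial_\gamma u,\qquad
f=\omega_u(\partial_\alpha u)\sigma^\alpha,\qquad \tau=\sqrt{\det g}\,\tau(u).
\]
Then
\begin{equation}\label{eq:sys}
-\Div\sigma=h\coloneqq f-\tau,\qquad \sigma\cdot\nabla u\ge c|\nabla u|^n,\quad|\sigma|\le C|\nabla u|^{n-1},\quad|f|\le C|\nabla u|^n .
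\end{equation}
By approximation, equations of this kind can be tested with maps in $W_0^{1,n}\cap L^\infty$.

\subsection{Reduction to an Estimate for the Right-Hand Side}

The exponents $q\in(n-1,n)$ and $\beta\in(0,1)$ will be fixed in Lemma \ref{lem:decay}. Let $p>n$ be conjugate to $p'=q/(n-1)$, and let $\kappa=1-n/p$. For $B=B(x,r)\subset B^n$ and $\phi\in W_0^{1,p}(B,\R^m)$ set
\[
\Phi(B)=\Bigl(r^{q-n}\int_B|\nabla u|^q\Bigr)^{\frac{n-1}q},\qquad
\|\phi\|_B=r^\kappa\|\nabla\phi\|_{L^p},\qquad
[h]_B=\sup_{\|\phi\|_B\le1}\int h\cdot\phi .
\]
The inequalities of H\"older and Morrey give, for $0\le l\le q$,
\begin{equation}\label{eq:basic}
\begin{gathered}
r^{l-n}\int_B|\nabla u|^l\le C\Phi(B)^{\frac l{n-1}},\qquad
\|\sigma\|_{L^{p'}(B)}\le Cr^\kappa\Phi(B),\\
|\phi(y)-\phi(z)|\le C(|y-z|/r)^\kappa\|\phi\|_B .
\end{gathered}
\end{equation}
We call $B$ \emph{admissible} if the concentric ball $10B$ lies in $B^n$. For a finite, absolutely continuous measure $\nu$ on $B^n$ put
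\[
\nu^*(B)=\sup_{\rho\ge r}\Bigl(\frac r\rho\Bigr)^\beta\nu(B(x,\rho)),\qquad
\Theta(B)=\Bigl(\frac r{1-|x|}\Bigr)^\beta .
\]
A \emph{control function} is a function of the form $\Lambda=\nu^*+c\,\Theta$ with $c>0$. Directly from the definition,
\begin{equation}\label{eq:Lambda}
\Lambda(2B)\le2^\beta\Lambda(B),\qquad
\Lambda(B')\le C\Lambda(B)\quad\text{if $B$ is admissible and $B'\subset5B$}.
\end{equation}

\begin{lemma}\label{lem:decay}
One can choose $q$ and $\beta$ so that the following holds. If $\Lambda$ is a control function and $[h]_B\le\Lambda(B)$ for all admissible $B$, then
\[
\Phi(B)\le C\Lambda(B)+C\|\nabla u\|_{L^n}^{n-1}\Theta(B)\qquad\text{for all }B\subset B^n.
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:onestep}
\Phi(\tfrac12B)\le4^{-\beta}\Phi(B)+C[h]_B .
\end{equation}
By scaling, let $B$ have radius $1$. Write $q=n-\delta$ with $\delta\le\frac12$, so that $p=q/(1-\delta)$. Let $w=\zeta(u-\bar u)$, where $\zeta\in C_c^\infty(B)$ equals $1$ on $\frac12B$ and $\bar u$ is the mean of $u$ over $B\setminus\frac12B$. The stability theorem for the Hodge decomposition \cite{IS} gives
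\[
|\nabla w|^{-\delta}\nabla w=\nabla\phi+H,\qquad\phi\in W_0^{1,p}(B,\R^m),\qquad\|H\|_{L^p}\le C\delta\|\nabla w\|_{L^q}^{1-\delta},
\]
with $C$ independent of $\delta$. Let $I$ and $I'$ be the integrals of $|\nabla u|^q$ over $B$ and $\frac12B$. Testing \eqref{eq:sys} with $\phi$ and using Poincar\'e's inequality on the annulus, we get
\[
I'\le C(I-I')+C\delta I+C[h]_BI^{1/p},\qquad\text{hence}\qquad
I'\le\frac{C(1+2\delta)}{1+C}\,I+C_\delta[h]_B^{p'} .
\]
Fix $\delta$ so small that $2^\delta C(1+2\delta)<1+C$. This proves \eqref{eq:onestep} for some $\beta\in(0,1)$.

Now iterate \eqref{eq:onestep} along the admissible balls $2^iB$. The claim follows from $[h]_{2^iB}\le2^{i\beta}\Lambda(B)$ and the bound $\Phi\le C\|\nabla u\|_{L^n}^{n-1}$. The latter also covers balls which are not admissible.
\end{proof}

\begin{proposition}\label{prop:key}
There is $\eps_1>0$ with the following property. Let $\Lambda=\nu^*+c\,\Theta$ be a control function with $\nu\ge|\tau|\,dx$, and suppose that $\Phi\le\Lambda\le\eps_1$ on all balls in $B^n$. Then
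\[
[h]_B\le C\int_B|\tau|+C\Lambda(B)^{\frac n{n-1}}\qquad\text{for all admissible }B .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}, assuming Proposition \ref{prop:key}]
We may assume that $u$ is not constant. Put $\mu=|\nabla u|^ndx$ and $\Lambda_0=(|\tau|dx)^*+\|\nabla u\|_{L^n}^{n-1}\Theta$. We claim that, for a suitable $C_1\ge1$,
\begin{equation}\label{eq:ind}
\Phi\le C_1(2^{-k}\mu^*+\Lambda_0)\qquad\text{for all }k\ge0 .
\end{equation}
For $k=0$ this follows from Lemma \ref{lem:decay} and $[h]_B\le C\int_B|h|$.

Suppose that \eqref{eq:ind} holds for $k$, and call its right-hand side $\Lambda$. Then $\Lambda\le CC_1\eps_0$. Proposition \ref{prop:key} and Lemma \ref{lem:decay} give
\[
\Phi\le C_2\Lambda_0+C_2(C_1\eps_0)^{\frac1{n-1}}\Lambda
\]
with $C_2$ independent of $C_1$ and $k$. If $C_1\ge2C_2$ and $\eps_0$ is small, this is at most $\frac12C_1\Lambda_0+\frac12\Lambda$, which is \eqref{eq:ind} for $k+1$. Letting $k\to\infty$ we obtain $\Phi\le C_1\Lambda_0$, and the theorem follows from \eqref{eq:basic}.
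\end{proof}

The rest of this section proves Proposition \ref{prop:key}. Fix an admissible ball $B$ of radius $r$ and set
\[
v=\Lambda(B)^{\frac1{n-1}} .
\]
This number is as small as we wish, and $\Phi(B')\le Cv^{n-1}$ for all $B'\subset5B$.

\subsection{Cutting Out the Branches}

\begin{lemma}\label{lem:cut}
Let $0<\delta\le400^{-\beta}$. There are
\begin{itemize}
\item a set $Z\subset5B$ of at most $C/\delta$ points, containing the centre of $B$,
\item at most countably many admissible balls $B_j=B(x_j,r_j)\subset5B$,
\item Lipschitz functions $\varphi_j\ge0$ supported in $B_j$, with $|\nabla\varphi_j|\le C/r_j$ and $\chi\coloneqq1-\sum_j\varphi_j\ge0$,
\end{itemize}
such that the following holds with $d=\dist(\cdot,Z)$, $d_j=d(x_j)$ and constants independent of $\delta$.
\begin{enumerate}
\item[(i)] $r_j\le d_j/40$, $\ \sum_jr_j/d_j\le C$, $\ \sum_j\Lambda(B_j)\le Cv^{n-1}$ and $\Lambda(B_j)\le C\delta v^{n-1}$.
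\item[(ii)] $|u(x)-u_{B(x,d(x)/4)}|\le Cv$ for a.e.\ $x\in4B$ with $\chi(x)>0$.
\item[(iii)] $-\Div(\chi\sigma)=\chi f+R$ with $\|R\|_{L^1(5B)}\le Cv^{n-1}$.
\item[(iv)] $\int_{B(x,d(x)/16)}\chi|\nabla u|^n\le Cv^n$ for $x\in3B\setminus Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a ball $B'\subset5B$ heavy if $\nu(B')>\delta v^{n-1}$. The radii of heavy balls are bounded below, since $\nu$ is absolutely continuous. Choose disjoint heavy balls successively, each with radius at most twice the infimum of the radii still available. This stops after at most $C/\delta$ steps. Let $Z$ consist of their centres and the centre of $B$. Every heavy ball $B(x,\rho)$ meets a chosen ball of radius at most $2\rho$, so $d(x)\le3\rho$. Therefore
\[
\nu(B(x,d(x)/4))\le\delta v^{n-1}\qquad\text{for }x\in4B\setminus Z .
\]
For such $x$ let $\rho(x)$ be the largest $\rho\in[0,d(x)/4]$ with $\nu(B(x,\rho))\ge v^{n-1}(\rho/d(x))^\beta$. Then $(\rho(x)/d(x))^\beta\le\delta$. Maximality and the bound $\Lambda(B(x,d(x)/4))\le Cv^{n-1}$ give
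\begin{equation}\label{eq:stop}
\Lambda(B(x,\rho))\le Cv^{n-1}(\rho/d(x))^\beta\qquad\text{for }\rho(x)<\rho\le d(x)/4 .
\end{equation}

By Vitali's lemma there are disjoint balls $B(x_j,\rho_j)$, with $\rho_j=\rho(x_j)>0$, such that the balls $B(x_j,5\rho_j)$ cover $\{\rho>0\}$. Order them by non-increasing radius and put $r_j=10\rho_j$. Disjointness gives
\[
\sum_j(\rho_j/d_j)^\beta\le v^{1-n}\nu(5B)\le C .
\]
Together with \eqref{eq:stop} this proves (i).

Let $\psi_j$ be a cutoff function supported in $B_j$ and equal to $1$ on $\frac12B_j$. In the spirit of \cite{HP}, set
\[
\varphi_j=\max_{i\le j}\psi_i-\max_{i<j}\psi_i ,\qquad \varphi_1=\psi_1 .
\]
The ordering gives $|\nabla\varphi_j|\le C/r_j$. If $x\in4B\setminus Z$ and $\chi(x)>0$, then $\rho(x)=0$. Thus (ii) follows from \eqref{eq:stop} by summing Poincar\'e's inequality over dyadic radii.

Statement (iii) holds with $R=\sum_j\sigma\nabla\varphi_j-\chi\tau$. The series converges in $L^1$ because $\|\sigma\nabla\varphi_j\|_{L^1}\le C\Lambda(B_j)$.

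For (iv) let $B'=B(x,d(x)/8)$. By (ii), $|u-u_{B'}|\le Cv$ a.e.\ on $B'\cap\{\chi>0\}$. Let $T$ be the nearest point projection of $\R^m$ onto the closed ball of this radius $Cv$. Test (iii) with $\zeta T(u-u_{B'})$, where $\zeta$ is a cutoff function for $\frac12B'$ in $B'$. The truncation is inactive where $\chi>0$, so
\[
\int\zeta\chi|\nabla u|^n\le Cv\int\zeta\chi|\nabla u|^n+Cv\int|\sigma||\nabla\zeta|+Cv\|R\|_{L^1(5B)} .
\]
The first term on the right is absorbed, and the other two are at most $Cv^n$.
\end{proof}

\subsection{The Flux Through a Neck}

Remove from $(0,r/2)$ the intervals $[|z-z'|/100,\,100|z-z'|]$ for all distinct $z,z'\in Z$. Of the remaining components $(a,b)$ keep those with $b>e^4a$. The last one has $a=0$. For each kept interval, $Z$ splits into clusters of diameter at most $a/100$ and mutual distance at least $100b$. Choose one point $z$ in each cluster and form the annulus
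\[
\{x:\ a<|x-z|_{g(z)}<b\}.
\]
We call those annuli which meet $B$ the \emph{necks}. There are at most $C_\delta$ necks, they lie in $3B$, and $d(x)\simeq|x-z|$ on each of them. Two necks are either exterior to each other, or one lies in the hole of the other. A point $x\in B$ with $2a<d(x)<b/2$ lies in a neck. So on the rest of $B$ the function $d$ ranges over at most $C_\delta$ dyadic intervals, and Lemma \ref{lem:cut}(iv) gives
\begin{equation}\label{eq:thick}
\int_{B\setminus\text{necks}}\chi|f|\le C_\delta v^n .
\end{equation}

Fix a neck. After a linear change of variables $g(z)$ is Euclidean. Write $x=z+e^{-t}\theta$ with $(t,\theta)\in I\times S^{n-1}$, where $I\subset(0,\infty)$ may be unbounded. Let $\nn=-\theta$ and $D=e^{-t}\nabla$, so that $(Du)\nn=\partial_tu$. In this subsection we multiply $\sigma$ by $e^{-(n-1)t}$, and $f$ and $R$ by $e^{-nt}$, without renaming them. Integrals are taken with respect to $dt\,d\theta$, and $\av{\cdot}$ is the mean over $S^{n-1}$. Set
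\[
\gamma=\av u,\qquad w=u-\gamma,\qquad\lambda=\av{\chi\sigma\nn},\qquad|\xi|^{n-2}\xi=\lambda .
\]
Thus $\lambda(t)$ is the flux and $\xi(t)$ is the corresponding velocity.

\begin{lemma}\label{lem:neck}
We have $\xi\in L^n(I)$, $|\xi|\le Cv$ and
\[
\int_I\bigl|\av{\chi f}-\omega_\gamma(\xi)\lambda\bigr|\,dt\le Cv^n .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Preliminary bounds.} For every interval $J\subset I$ of length $1$, Lemma \ref{lem:cut} gives
\begin{equation}\label{eq:unit}
\int_{J\times S^{n-1}}|Du|^{n-1}\le Cv^{n-1},\qquad\int_{J\times S^{n-1}}\chi|Du|^n\le Cv^n .
\end{equation}
By (ii) and the trace inequality, $|w|\le Cv$ a.e.\ on $\{\chi>0\}$. By (i) and \eqref{eq:basic},
\begin{equation}\label{eq:side}
\int_{I\times S^{n-1}}(1-\chi)|Du|^l\le Cv^l\sum_j(r_j/d_j)^{n-l}\le Cv^l\qquad\text{for }l=0,1,2 .
\end{equation}
Here we used $n\ge3$. Radial test functions in (iii) show that $\lambda'=-\av{\chi f+R}$. Hence $\int_J(|\lambda|+|\lambda'|)\le Cv^{n-1}$, and so $|\xi|\le Cv$. Also $|\xi|^n\le C\av{|Du|^n}\in L^1(I)$.

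Call a function \emph{negligible} if its norm in $L^1(I\times S^{n-1})$ is at most $Cv^n$. By \eqref{eq:unit} and \eqref{eq:side}, the functions
\[
e^{-t}\chi(v+|Du|)^n\qquad\text{and}\qquad(1-\chi)v^{n-2}(v+|Du|)^2
\]
are negligible. The first accounts for the metric: up to relative errors $O(e^{-t})$ we have $\sigma=|Du|^{n-2}Du$, and up to $O(e^{-t}|Du|^n)$ we have $f=F(u,Du)$, where
\[
F(y,A)=|A|^{n-2}\sum_\alpha\omega_y(A_\alpha)A_\alpha .
\]

\emph{Step 2: The neck is almost radial.} As in \cite{SU}, we test with $u$ minus a radial map. Put
\[
G=Du-\xi\otimes\nn,\qquad Q=(|\xi|+|G|)^{n-2}|G|^2,\qquad X=\int\chi Q,\qquad Y=\int|\xi|^n|w|^2 .
\]
Then $X<\infty$. The angular part of $G$ is that of $Du$. So Poincar\'e's inequality on $S^{n-1}$ and \eqref{eq:side} yield
\begin{equation}\label{eq:Y}
Y\le Cv^2X+Cv^{n+2}.
\end{equation}
Since $\av w=0$, we have $|\av{\chi w}|\le\av{1-\chi}+\av{|w|^2}$. Therefore
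\begin{equation}\label{eq:mean}
\int_I|\xi|^n|\av{\chi w}|\,dt\le C(v^n+Y).
\end{equation}

By the monotonicity of $A\mapsto|A|^{n-2}A$, up to negligible terms,
\[
c\chi Q\le(\chi\sigma-\lambda\otimes\nn)\cdot G .
\]
Now $G=Dw+(\gamma'-\xi)\otimes\nn$, while $\av{\chi\sigma\nn}=\lambda$ and $\av{\partial_tw}=0$. So the spherical mean of the right-hand side is $\av{\chi\sigma\cdot Dw}$.

Let $\eta(t)$ be a piecewise linear cutoff function in $I$ which rises from $0$ to $1$ on one unit interval and returns to $0$ on another. Testing (iii) with $\eta T(w)$, for a truncation $T$ at level $Cv$ as before, gives
\[
\int\eta\chi\sigma\cdot Dw\le\int\eta\chi F(u,Du)\cdot w+Cv^n .
\]
The vector $\bar F=F(\gamma,\xi\otimes\nn)=\omega_\gamma(\xi)\lambda$ depends only on $t$, and
\[
|F(u,Du)-\bar F|\le C\bigl(|\xi|^n|w|+|\xi|^{n-1}|G|+|G|^n\bigr).
\]
With \eqref{eq:mean} we obtain $\int\eta\chi Q\le C(v^n+Y+\sqrt{XY}+vX)$. The unit intervals at the finite ends of $I$ contribute at most $Cv^n$ to $X$. If $I$ is unbounded, we let the second unit interval tend to infinity. So $X$ obeys the same bound. As $v$ is small, \eqref{eq:Y} implies
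\begin{equation}\label{eq:XY}
X+Y\le Cv^n .
\end{equation}

\emph{Step 3: The linear terms.} Both $F(y,A)$ and $|A|^{n-2}A\nn$ are even in the angular part of $A$. On $\{\chi>0\}$ we therefore have
\begin{align}
F(u,Du)&=\bar F+L_1w+L_2G\nn+O(|\xi|^n|w|^2+Q),\label{eq:T1}\\
|\xi|\,|Du|^{n-2}(Du)\nn&=|\xi|\lambda+L_3G\nn+O(Q).\label{eq:T2}
\end{align}
The matrices $L_i$ depend only on $t$. They satisfy $|L_1|\le C|\xi|^n$, $|L_2|\le C|\xi|^{n-1}$ and
\[
L_3=|\xi|^{n-1}\mathrm{Id}+(n-2)|\xi|^{n-3}\xi\otimes\xi\ge|\xi|^{n-1}\mathrm{Id}.
\]
Indeed, for $|G|<|\xi|/2$ this is Taylor's formula, and otherwise every term is $O(|G|^n)$.

Multiply \eqref{eq:T2} by $\chi$ and take the spherical mean. By the definition of $\lambda$, the left-hand side cancels the first term on the right up to negligible errors. Hence \eqref{eq:XY} gives
\[
\int_I|\xi|^{n-1}|\av{\chi G\nn}|\,dt\le Cv^n .
\]
Now treat \eqref{eq:T1} in the same way. The last estimate, \eqref{eq:mean} and \eqref{eq:XY} prove the lemma.
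\end{proof}

\subsection{The Gauge}

We define a continuous map $P:\R^n\setminus Z\to SO(m)$, working from the outside inwards. It equals $\mathrm{Id}$ far away and is locally constant off the necks. On each neck it depends only on $t$ and solves
\[
P'=-\omega_\gamma(\xi)P .
\]
By Lemma \ref{lem:neck}, $P\in W^{1,n}_{\mathrm{loc}}(\R^n)$ and
\begin{equation}\label{eq:P}
|\nabla P|\le Cv/d,\qquad|P-\mathrm{Id}|\le Cv\bigl(1+\log(r/d)\bigr)\quad\text{on }B .
\end{equation}
For a constant vector $\phi_0$, the antisymmetry of $\omega$ gives on each neck
\begin{equation}\label{eq:cancel}
\av{\chi(f\cdot P\phi_0-\sigma\cdot(DP)\phi_0)}=\bigl(\av{\chi f}-\omega_\gamma(\xi)\lambda\bigr)\cdot P\phi_0 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:key}]
For $L>0$ let $h_L=|h|\mathbf 1_{\{|h|>L\}}+|\tau|$. Let $K\ge0$ be the least constant such that
\begin{equation}\label{eq:K}
\int h\cdot\phi\le\int h_L|\phi|+K\Lambda(B)^{\frac n{n-1}}\|\phi\|_B
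\end{equation}
for all admissible $B$ and all $\phi\in W_0^{1,p}(B,\R^m)$. It is finite, because $\{|h|\le L\}$ contributes at most $CLr^n\|\phi\|_B$ and $\Lambda(B)\ge cr^\beta$. It suffices to bound $K$ by a constant depending only on $n$ and $N$, and then to let $L\to\infty$.

Fix $B$ and $\phi$ with $\|\phi\|_B=1$, and carry out the constructions above. Testing \eqref{eq:sys} with $(P-\mathrm{Id})\phi$ and inserting $1=\chi+\sum_j\varphi_j$, we find
\begin{align*}
\int h\cdot\phi={}&\int\chi\bigl(f\cdot P\phi-\sigma\cdot(\nabla P)\phi\bigr)-\int\sigma\cdot(P-\mathrm{Id})\nabla\phi-\sum_j\int\varphi_j\sigma\cdot(\nabla P)\phi\\
&-\int\chi\tau\cdot P\phi+\sum_j\int h\cdot\varphi_jP\phi .
\end{align*}

Each term in the first line is at most $C_\delta v^n$. For the first one we use \eqref{eq:thick} off the necks. On a neck centred at $z$ we replace $\phi$ by $\phi(z)$. By \eqref{eq:basic} and \eqref{eq:unit} this costs at most $C\sum_{k\ge0}2^{-k\kappa}v^n$, and then \eqref{eq:cancel} and Lemma \ref{lem:neck} apply. For the second term we cover $\{d\simeq2^{-k}r\}$ by balls of radius $C2^{-k}r$ centred in $Z$, using $B$ itself for the first few $k$. Then \eqref{eq:basic} and \eqref{eq:P} give the bound $C_\delta\sum_k(k+1)2^{-k\kappa}v^n$. The third term is at most $Cv\sum_j\Lambda(B_j)$.

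In the second line we apply \eqref{eq:K} on each $B_j$. We have $\|\varphi_jP\phi\|_{B_j}\le C$ and, since $P$ is orthogonal, $|\varphi_jP\phi|=\varphi_j|\phi|$. By Lemma \ref{lem:cut}(i), the second line is at most
\[
\int\Bigl(\chi+\sum_j\varphi_j\Bigr)h_L|\phi|+CK\sum_j\Lambda(B_j)^{\frac n{n-1}}
\le\int h_L|\phi|+CK\delta^{\frac1{n-1}}v^n .
\]
Thus $K\le C\delta^{1/(n-1)}K+C_\delta$. Fixing $\delta$ small gives $K\le2C_\delta$.
\end{proof}

This completes the proof of Theorem \ref{thm:elliptic}.

\section{Estimates at a Fixed Time}

From now on constants may also depend on $M$. We write $W=|\nabla u|$ and $f=\tau(u)-\Delta_nu$.

\subsection{Higher Integrability Below the Bubble Energy}

\begin{lemma}\label{lem:osc}
There are $\delta_0,r_0>0$ with the following property. Let $u\in W^{1,n}(M,N)$ with $\tau(u)\in L^2$, let $r\le r_0$, and suppose that $|u(x)-u(y)|\le\delta_0$ whenever $\dist(x,y)\le r$. Then
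\[
\int_MW^{2n}\le C\bigl(r^{-n}E(u)^2+\|\tau(u)\|_{L^2}^2\bigr).
\]
\end{lemma}

\begin{proof}
We use the real-variable lemma of Caffarelli and Peral \cite{CP}, in the form due to Shen \cite[Section 4.2]{Shen}. Let $F\in L^1(8B_0)$ and $G\in L^2(8B_0)$ be non-negative. Suppose that for every ball $B$ with $4B\subset8B_0$ there is $F_B\ge0$ such that
\[
F\le F_B+C_0\fint_{4B}F\quad\text{on }2B,\qquad\fint_{2B}F_B\le\eta\fint_{4B}F+C_0\fint_{4B}G .
\]
If $\eta\le\eta_0(n,C_0)$, then $\fint_{B_0}F^2\le C(\fint_{8B_0}F)^2+C\fint_{8B_0}G^2$.

Work in normal coordinates on a ball $8B_0$ of radius $r/2$. Given $B$, let $\tilde u:4B\to\R^m$ minimize the Euclidean $n$-energy with the boundary values of $u$. It takes values in the closed convex hull of $u(4B)$, so $|u-\tilde u|\le\delta_0$. Testing both equations with $u-\tilde u$ gives
\[
\int_{4B}|\nabla u-\nabla\tilde u|^n\le C(r_0+\delta_0)\int_{4B}W^n+C\int_{4B}|\tau(u)| .
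\]
Uhlenbeck's estimate \cite{Uhlenbeck} gives $\sup_{2B}|\nabla\tilde u|^n\le C\fint_{4B}W^n$. For small $r_0$ and $\delta_0$ the lemma applies with $F=W^n$, $G=|\tau(u)|$ and $F_B=C|\nabla u-\nabla\tilde u|^n$. It remains to sum over a cover of $M$ with bounded overlap.
\end{proof}

\begin{proposition}\label{prop:2n}
Let $E_0<\infty$, $E_1<E_*$ and $R>0$. Suppose that $u\in W^{1,n}(M,N)$ has $\tau(u)\in L^2$, total energy at most $E_0$, and energy at most $E_1$ on every ball of radius $R$. Then
\[
\int_MW^{2n}\le C\bigl(1+\|\tau(u)\|_{L^2}^2\bigr),\qquad C=C(M,N,E_0,E_1,R).
\]
\end{proposition}

\begin{proof}
It suffices to find $c>0$ such that the hypothesis of Lemma \ref{lem:osc} holds with $r^n=c/(1+\|\tau(u)\|_{L^2}^2)$. Suppose there is none. All maps in question are continuous by Remark \ref{rem:cont}. So there are such maps $u_k$ and radii $r_k$ with
\[
r_k^n\bigl(1+\|\tau(u_k)\|_{L^2}^2\bigr)\to0,\qquad\max_{\dist(x,y)\le r_k}|u_k(x)-u_k(y)|=\delta_0 .
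\]
Let the maximum be attained at $(x_k,y_k)$, and put $U_k(x)=u_k(\exp_{x_k}(r_kx))$. The rescaled metrics converge to the Euclidean one, and the rescaled tension fields tend to $0$ in $L^2$. By Lemma \ref{lem:osc}, $\nabla U_k$ is bounded in $L^{2n}_{\mathrm{loc}}$. Hence a subsequence converges locally uniformly to a non-constant map $U:\R^n\to N$ of energy at most $E_1$.

Testing with $\zeta(U_k-U)$ for cutoff functions $\zeta$, and using monotonicity, shows that the convergence is strong in $W^{1,n}_{\mathrm{loc}}$. Thus $\tau(U)=0$. By conformal invariance, and because a point has zero $n$-capacity, $U$ is a weakly $n$-harmonic map on $S^n$. This contradicts $E_1<E_*$.
\end{proof}

\subsection{A Bochner Inequality}

Let $u$ be a smooth map between Riemannian manifolds. Let $a$ and $b$ be functions of $W$ such that $a\nabla u$ and $b\nabla u$ are smooth and the latter has compact support. Integrating by parts twice and commuting covariant derivatives gives
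\begin{equation}\label{eq:Bochner}
\int\Div(b\nabla u)\cdot\Div(a\nabla u)=\int ab\bigl(|\nabla^2u|^2+\mathcal R\bigr)+(ab)'W|\nabla W|^2+a'b'|du(\nabla W)|^2 .
\end{equation}
All derivatives are covariant. With $u_\alpha$ the derivatives in an orthonormal frame,
\[
\mathcal R=\mathrm{Ric}(\nabla u,\nabla u)-\sum_{\alpha,\gamma}\langle R^N(u_\alpha,u_\gamma)u_\gamma,u_\alpha\rangle .
\]

\begin{lemma}\label{lem:Bochner}
Let $b:[0,\infty)\to[0,1]$ be smooth and non-decreasing, with $b=0$ on $[0,1]$ and $b=1$ near infinity. Put $\Gamma(s)=\int_0^s(b(\rho)\rho^{n-2})^{1/2}d\rho$. If $u\in W^{1,2n}(M,N)$ and $\tau(u)\in L^2$, then
\[
\|b(W)\nabla u\|_{W^{1,2}}\le C_b\bigl(\|\Delta_nu\|_{L^2}+\|W^{n-1}\|_{L^1}\bigr),
\]
and, with $C$ independent of $b$,
\[
\int_M\Div(b(W)\nabla u)\cdot\tau(u)\ge\int_M|\nabla\Gamma(W)|^2-C\int_Mb(W)W^{n+2}.
\]
\end{lemma}

\begin{proof}
The first bound is a version of the second-order estimate in \cite{CM}. Choose smooth maps $\xi_j\to u-\Delta_nu$ in $L^2$. Let $u_j:M\to\R^m$ solve
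\[
u_j-\Div\sigma_j=\xi_j,\qquad\sigma_j=a_j\nabla u_j,\qquad a_j=(j^{-1}+W_j^2)^{\frac{n-2}2},\qquad W_j=|\nabla u_j| .
\]
These maps are smooth by the $C^{1,\alpha}$-theory of \cite{Tolksdorf,Uhlenbeck} and Schauder estimates. Monotonicity gives $u_j\to u$ in $W^{1,n}$, and so $\Div\sigma_j\to\Delta_nu$ in $L^2$.

Apply \eqref{eq:Bochner} with flat target and both weights equal to $a_j$. The last two terms are non-negative, so
\[
c\int|\nabla\sigma_j|^2\le\int a_j^2|\nabla^2u_j|^2\le\int|\Div\sigma_j|^2+C\int|\sigma_j|^2 .
\]
By interpolation, $\|\sigma_j\|_{W^{1,2}}\le C(\|\Div\sigma_j\|_{L^2}+\|\sigma_j\|_{L^1})$. Since $a_j\ge1$ where $b(W_j)>0$, the fields $b(W_j)\nabla u_j$ obey the same bound, with a constant $C_b$. They converge weakly in $W^{1,2}$ to $b(W)\nabla u$.

Next apply \eqref{eq:Bochner} with the weights $a_j$ and $b$. Using $|\nabla W_j|\le|\nabla^2u_j|$ and lower semicontinuity, we get
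\[
\int\Div(b(W)\nabla u)\cdot\Delta_nu\ge\int|\nabla\Gamma(W)|^2-C\int b(W)W^n .
\]
Finally, $b(W)\nabla u=\Pi(u)b(W)\nabla u$, so the normal part of its divergence is bounded by $Cb(W)W^2$. As $f$ is normal, $|\Div(b(W)\nabla u)\cdot f|\le Cb(W)W^{n+2}$.
\end{proof}

\section{Regularity and Uniqueness}

Let $u$ be a weak solution. For almost every $t$ we have $\tau(u(t))=\partial_tu(t)\in L^2(M)$.

\subsection{The Gradient Bound}

\begin{lemma}\label{lem:short}
If $\limsup_{s\searrow t_0}E(u(s))<E(u(t_0))+E_*$, then $W\in L^{2n}(M\times(t_0,t_1))$ for some $t_1>t_0$. The same holds to the left of $t_0>0$ if the hypothesis is satisfied for $s\nearrow t_0$.
\end{lemma}

\begin{proof}
Choose $E_1<E_*$ and $\delta>0$ such that $E(u(s))\le E(u(t_0))+E_1-2\delta$ for $s$ near $t_0$ on the given side. Cover $M$ by finitely many balls $B(x_i,R)$ such that $u(t_0)$ has energy at most $\delta$ on each $B(x_i,2R)$. The energy on the complement of this ball is weakly lower semicontinuous. So $u(s)$ has energy at most $E_1$ on each $B(x_i,2R)$ when $s$ is close to $t_0$. Now integrate Proposition \ref{prop:2n} in time.
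\end{proof}

\begin{proposition}\label{prop:Lip}
Suppose that $W\in L^{2n}(M\times(t_0,t_1))$. Then $E(u(t))$ is absolutely continuous on $[t_0,t_1]$, with derivative $-\|\partial_tu\|_{L^2}^2$. For every $\delta>0$ there is $C_\delta$, depending also on $u$, such that
\begin{equation}\label{eq:Lip}
\|\nabla u(t)\|_{L^\infty}^n\le C_\delta+\frac\delta{t-t_0}\qquad\text{for }t_0<t\le t_1 .
\end{equation}
If $u(t_0)$ is Lipschitz, then $\nabla u$ is bounded on $M\times[t_0,t_1]$.
\end{proposition}

\begin{proof}
We use the following chain rule \cite[Lemme 3.3]{Brezis}. Let $\mathcal F$ be convex and lower semicontinuous on a Hilbert space $H$. If $u\in W^{1,2}(t_0,t_1;H)$, $\xi\in L^2(t_0,t_1;H)$ and $\xi(t)\in\partial\mathcal F(u(t))$ a.e., then $\mathcal F(u(t))$ is absolutely continuous on $[t_0,t_1]$ with derivative $(\xi,\partial_tu)$.

\emph{Step 1: The energy.} Take $H=L^2(M,\R^m)$, $\mathcal F=E$ and $\xi=-\Delta_nu=f-\partial_tu$. Since $f\perp\partial_tu$, we get the energy identity. Together with weak continuity it implies $u\in C([t_0,t_1];W^{1,n})$. In particular,
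\begin{equation}\label{eq:equi}
\sup_t\int_{\{W(t)>\ell\}}W(t)^n\to0\qquad\text{as }\ell\to\infty .
\end{equation}

\emph{Step 2: Level sets.} Let $b$ be as in Lemma \ref{lem:Bochner}. Take $\mathcal F(u)=\int_M\int_0^{|\nabla u|}b(\rho)\rho\,d\rho$ and $\xi=-\Div(b(W)\nabla u)$. By that lemma the chain rule applies, and
\[
\frac d{dt}\mathcal F(u)+\int_M|\nabla\Gamma(W)|^2\le C\int_Mb(W)W^{n+2}.
\]
Let $\zeta:[t_0,t_1]\to[0,1]$ be Lipschitz and non-decreasing, with $\zeta(t_0)=0$. Multiply by $\zeta$, integrate, and let $b$ increase to $\mathbf 1_{(\ell,\infty)}$, where $\ell\ge1$. With $Z=(W^{n/2}-\ell^{n/2})_+$ we obtain
\[
\zeta(t)\int_M(W(t)^2-\ell^2)_++\int_{t_0}^t\!\int_M\zeta|\nabla Z|^2\le C\int_{t_0}^t\!\int_{\{W>\ell\}}\bigl(\zeta'W^2+\zeta W^{n+2}\bigr)<\infty .
\]
On $\{W>\ell\}$ we have $W^{n+2}\le CW^2Z^2+C\ell^nW^2$. By \eqref{eq:equi} and the inequalities of H\"older and Sobolev,
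\[
\int_MW^2Z^2\le o(1)\int_M\bigl(|\nabla Z|^2+Z^2\bigr)\qquad\text{as }\ell\to\infty,
\]
uniformly in $t$. Since $Z^2\le W^2Z^2$, this term can be absorbed for large $\ell$. Write $z_\ell=(W-\ell)_+$. For large $k$ and $\ell\in[k,2k]$ we conclude that
\begin{equation}\label{eq:DG}
\zeta(t)\int_Mz_\ell(t)^2+k^{n-2}\int_{t_0}^t\!\int_M\zeta\bigl(|\nabla z_\ell|^2+z_\ell^2\bigr)\le C\int_{t_0}^t\!\int_{\{W>\ell\}}(\zeta'+k^n\zeta)W^2 .
\end{equation}

\emph{Step 3: Iteration.} Let $\delta\le1$ and $t_0+\delta k^{-n}\le s\le t_1$. Put
\[
k_j=(2-2^{-j})k,\qquad s_j=s-\tfrac12(1+2^{-j})\delta k^{-n},\qquad y_j=k^{2n-2}\int_{s_j}^s\!\int_Mz_{k_j}^2 .
\]
Use \eqref{eq:DG} for $t\le s$, with $\ell=\frac12(k_j+k_{j+1})$ and with $\zeta$ rising linearly from $0$ to $1$ on $[s_j,s_{j+1}]$. On $\{W>\ell\}$ we have $W\le C2^jz_{k_j}$, so the right-hand side is at most $C8^jk^{2-n}y_j/\delta$. Moreover $z_{k_{j+1}}^2\le(2^{j+2}/k)^{4/n}z_\ell^{2+4/n}$. The parabolic Sobolev inequality
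\[
\iint z^{2+4/n}\le C\Bigl(\sup_t\int z^2\Bigr)^{2/n}\iint\bigl(|\nabla z|^2+z^2\bigr)
\]
now gives
\[
y_{j+1}\le C^{j+1}(y_j/\delta)^{1+2/n},
\]
where all powers of $k$ have cancelled. Furthermore $y_0\le\iint_{\{W>k\}}W^{2n}$, which tends to $0$ as $k\to\infty$, uniformly in $s$. Hence $y_j\to0$ whenever $k\ge k(\delta)$. Then $W\le2k$ just before time $s$, and at time $s$ by weak continuity. Choosing $k^n=\max\{k(\delta)^n,\delta/(s-t_0)\}$ and renaming $\delta$ proves \eqref{eq:Lip}.

If $k\ge\|\nabla u(t_0)\|_{L^\infty}$, there is no initial term in Step 2. We may then take $\zeta\equiv1$, $s_j=t_0$ and $s=t_1$, which gives the last statement.
\end{proof}

\subsection{Proof of the Main Theorem}

For $y,\bar y\in N$, the component of $y-\bar y$ normal to $T_yN$ is bounded by $C|y-\bar y|^2$. So for two maps $u,\bar u$ into $N$, with corresponding terms $f,\bar f$, monotonicity gives the pointwise inequality
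\begin{equation}\label{eq:stab}
-\bigl(|\nabla u|^{n-2}\nabla u-|\nabla\bar u|^{n-2}\nabla\bar u\bigr)\cdot\nabla(u-\bar u)+(f-\bar f)\cdot(u-\bar u)\le C\bigl(|\nabla u|^n+|\nabla\bar u|^n\bigr)|u-\bar u|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The energy of Hungerb\"uhler's solution has no upward jumps, so this solution satisfies \eqref{eq:J}. Let $u$ and $\bar u$ be two weak solutions with \eqref{eq:J} and the same initial value. Suppose that they differ, and let $[0,t_0]$ be the largest interval on which they agree. By Lemma \ref{lem:short}, both satisfy \eqref{eq:Lip} on some $(t_0,t_1]$.

Let $y(t)=\|u(t)-\bar u(t)\|_{L^2}^2$. The constant in \eqref{eq:stab} is independent of the maps. Choosing $\delta$ small, we therefore get
\[
y'\le\Bigl(C+\frac1{2(t-t_0)}\Bigr)y,\qquad\text{hence}\qquad y(t)\le C\Bigl(\frac{t-t_0}{s-t_0}\Bigr)^{1/2}y(s)\quad\text{for }t_0<s<t\le t_1 .
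\]
Both time derivatives lie in $L^2$, so $y(s)\le C(s-t_0)$. Letting $s\searrow t_0$ gives $y=0$ on $[t_0,t_1]$, a contradiction.

For the remaining statements put $T_0=0$ and
\[
T_{i+1}=\sup\{t>T_i:\ W\in L^{2n}(M\times(T_i,t))\}.
\]
By Lemma \ref{lem:short}, $T_{i+1}>T_i$. By Proposition \ref{prop:Lip}, the energy is continuous and non-increasing on $[T_i,T_{i+1})$, and $\nabla u$ is locally bounded on $M\times(T_i,T_{i+1})$. If $T_{i+1}$ is finite, then
\[
\lim_{t\nearrow T_{i+1}}E(u(t))\ge E(u(T_{i+1}))+E_* .
\]
Otherwise Lemma \ref{lem:short} would apply on both sides of $T_{i+1}$, contradicting its definition. So at most $E(u_0)/E_*$ of the times $T_1,T_2,\dots$ are finite.
\end{proof}

\section{Sharpness of the Threshold}

\subsection{The Least Energy of a Bubble}

We combine a Bochner formula, a refined Kato inequality and a sharp Sobolev-type inequality, as was done for Yang--Mills fields in \cite{GKS}.

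\begin{proof}[Proof of Theorem \ref{thm:sharp}(a)]
A non-constant weakly $n$-harmonic map $S^n\to N$ is a time-independent weak solution. It is Lipschitz by Theorem \ref{thm:main}, hence $C^1$ by \cite{Tolksdorf}, and smooth where its gradient does not vanish. By stereographic projection we view it as a map $u$ on $\R^n$ with $W\le C/(1+|x|^2)$.

On $\{W>0\}$ put $V=\nabla W/W$ and
\[
S_{\alpha\gamma}=V_\alpha u_\gamma+V_\gamma u_\alpha-\delta_{\alpha\gamma}\,du(V).
\]
The equation says that the covariant Hessian $\nabla^2u$ has trace $-(n-2)du(V)$. It follows that both $\nabla^2u\cdot S$ and $|S|^2$ equal $2|\nabla W|^2+(n-2)|du(V)|^2$. Hence
\begin{equation}\label{eq:Kato}
|\nabla^2u|^2\ge2|\nabla W|^2+(n-2)|du(V)|^2 .
\end{equation}

Apply \eqref{eq:Bochner} on $\{W>0\}$ with $a=W^{n-2}$ and $b=\zeta(W/\eps)/W$. Here $\zeta$ is smooth and non-decreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The left-hand side is zero. We have $b'\ge-b/W$, and the curvature assumption gives $\mathcal R\ge-\frac{n-1}nW^4$. Therefore
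\[
\int ab\bigl(|\nabla^2u|^2+(n-3)|\nabla W|^2-(n-2)|du(V)|^2\bigr)\le\frac{n-1}n\int abW^4 .
\]
Insert \eqref{eq:Kato} and let $\eps\to0$. We find that $W^{(n-1)/2}$ has its gradient in $L^2(\R^n)$ and that
\begin{equation}\label{eq:gap}
\int W^{n-3}|\nabla W|^2\le\frac1n\int W^{n+1}.
\end{equation}

Del Pino and Dolbeault \cite{DD} proved that, for $1<p\le\frac n{n-2}$, the function $(1+|x|^2)^{-1/(p-1)}$ attains the best constant in the scale-invariant inequality $\|z\|_{L^{2p}}\le C\|\nabla z\|_{L^2}^\vartheta\|z\|_{L^{p+1}}^{1-\vartheta}$. For $p=\frac{n+1}{n-1}$ and $z=W^{(n-1)/2}$ this inequality reads
\begin{equation}\label{eq:GN}
\int W^{n+1}\le K_n\Bigl(\int W^n\Bigr)^{2/n}\int W^{n-3}|\nabla W|^2 .
\end{equation}
Together with \eqref{eq:gap} it gives $\int W^n\ge(n/K_n)^{n/2}$.

The identity of $S^n$ corresponds to $W_0=2\sqrt n/(1+|x|^2)$, which is extremal in \eqref{eq:GN}. It also gives equality in \eqref{eq:gap}. Indeed $|\nabla W_0|^2=|x|^2W_0^4/n$, and $\int|x|^2W_0^{n+1}=\int W_0^{n+1}$ by inversion. Thus $(n/K_n)^{n/2}=\int W_0^n=n^{n/2}|S^n|$.
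\end{proof}

\subsection{A Bubble Emerging from a Point}

As in the two-dimensional examples \cite{BDV,Topping}, we use rotational symmetry and a barrier. Parametrize $S^n$ by $(\theta\sech s,\tanh s)$, with $\theta\in S^{n-1}$ and $s\in[-\infty,\infty]$. A continuous $O(n)$-equivariant map $S^n\to S^n$ has the form
\[
u=(\theta\sin\psi(s),-\cos\psi(s)).
\]
Where $0<\psi<\pi$ we write $\psi=2\arctan e^\phi$. In terms of $\phi$ the energy is $\frac1n|S^{n-1}|\int\sech^n\phi\,(\phi_s^2+n-1)^{n/2}ds$, and \eqref{eq:flow} becomes
\begin{equation}\label{eq:equiv}
\sech^ns\,\cosh^{n-2}\phi\;\phi_t=(a\phi_s)_s+(n-1)a\,(1-\phi_s^2)\tanh\phi,\qquad a=(\phi_s^2+n-1)^{\frac{n-2}2}.
\end{equation}
The M\"obius maps $\phi=\pm s+\mathrm{const}$ are stationary and have energy $E_*$. It suffices to prove Theorem \ref{thm:sharp}(b) with the identity replaced by the reflection $u_0$, which is given by $\phi=-s$.

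\begin{lemma}\label{lem:barrier}
Let $\delta=\delta(n)>0$ be small, and let $0<\rho(t)\le1$ satisfy $\rho'=\delta^2$. Put
\[
y=s-\log\rho,\qquad H(y)=\int_{-\infty}^ye^{nz}\cosh^{n-2}z\,dz,\qquad\bar\phi=y-\delta\rho^{n-1}H(y).
\]
On $\mathcal D=\{s\le1+\frac12\log\rho\}$ the function $\bar\phi$ is a supersolution of \eqref{eq:equiv} with $y-1\le\bar\phi\le y$. It defines a map which is smooth at the pole $s=-\infty$.
\end{lemma}

\begin{proof}
The map is smooth at the pole because $H$ is a polynomial in $e^{2y}$. Put $\eta=1-\bar\phi_s=\delta\rho^{n-1}H'(y)$. On $\mathcal D$ we have $e^{2y}\le e^2/\rho$, so $0<\eta\le C\delta$ and $0\le y-\bar\phi\le C\delta$. Since $\bar\phi_{ss}=-\eta\,(n+(n-2)\tanh y)$, the right-hand side of \eqref{eq:equiv} equals
\[
-a\eta\Bigl(\frac{2(n-1)}n(n-2\tanh y)+O(\delta)\Bigr)\le-\eta .
\]
Here we used $n\ge3$. On the other hand, $|\bar\phi_t|\le2\delta^2/\rho$ and $\sech s\le2\rho e^y$. So the absolute value of the left-hand side is at most $C\delta^2\rho^{n-1}H'(y)=C\delta\eta$.
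\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(b)]
For $k\ge1$ let $\rho(t)=\delta^2(t+1/k)$. Let $u_k$ be the solution from Theorem \ref{thm:main} whose initial value is the Lipschitz map
\[
\phi=\min\{s-\log\rho(0)-1,\,-s\}.
\]
These initial values have energy at most $2E_*$ and converge to $u_0$ in $L^2$. By uniqueness, $u_k$ is equivariant. Let $T_1$ be its first singular time. By Proposition \ref{prop:Lip}, $\nabla u_k$ is locally bounded on $S^n\times[0,T_1)$. So $u_k$ has a continuous angle $\psi$ there. We consider times $t<\min\{T_1,1\}$.

We first record a comparison principle. Let $\bar u$ be a smooth equivariant supersolution with angle $\bar\psi$, defined on $S^n$ or on $\mathcal D$. Suppose that $\psi\le\bar\psi$ initially, and that $\psi<\bar\psi$ on the lateral boundary if there is one. Test both equations with $w=(u_k-\bar u)\mathbf 1_{\{\psi>\bar\psi\}}$. The vector $\partial_t\bar u-\tau(\bar u)$ is a non-negative multiple of $(\theta\cos\bar\psi,\sin\bar\psi)$. The scalar product of the latter with $w$ is $\sin((\psi-\bar\psi)_+)$, which is non-negative as long as $\psi-\bar\psi<\pi$. During that time \eqref{eq:stab} and Gronwall's lemma give $w=0$. By continuity, $\psi\le\bar\psi$ throughout.

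Comparing $\psi$ with $u_0$, and $-\psi$ with a constant map, gives $0\le\psi\le2\arctan e^{-s}$. On the lateral boundary of $\mathcal D$ we have $-s=y-2<\bar\phi$. So we may also compare with the barrier of Lemma \ref{lem:barrier}. Since $-s<y$ outside $\mathcal D$, we obtain everywhere
\begin{equation}\label{eq:trap}
0\le\psi\le2\arctan\min\{e^s/\rho(t),\,e^{-s}\}.
\end{equation}
This gives a modulus of continuity for $u_k(t)$ at the poles. Away from the poles the energy bound gives one, since $\psi$ depends on a single space variable. By Lemma \ref{lem:osc}, $\nabla u_k\in L^{2n}$ up to time $\min\{T_1,1\}$. Hence $T_1>1$.

For $t\ge t'>0$ the modulus of continuity is independent of $k$. So on $S^n\times(t',1)$ the gradients $\nabla u_k$ are bounded in $L^{2n}$, and $\Delta_nu_k$ is bounded in $L^2$. By the energy identity, a subsequence converges in $C([0,1];L^2)$ to a map $u$ with $u(0)=u_0$, $\partial_tu\in L^2$ and $E(u(t))\le2E_*$. On $S^n\times(t',1)$ we have
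\[
\iint|\nabla u_k-\nabla u_l|^n\le C\|\Delta_nu_k-\Delta_nu_l\|_{L^2}\|u_k-u_l\|_{L^2}\to0 .
\]
Thus $u$ is a weak solution up to time $1$. By Proposition \ref{prop:Lip}, its energy is non-increasing on $(0,1]$. We continue it beyond time $1$ by Theorem \ref{thm:main}.

Finally, $u(t)$ satisfies \eqref{eq:trap} with $\rho=\delta^2t$ for $0<t\le1$. Its angle at $s=-\infty$ is therefore $0$, while that of $u_0$ is $\pi$. So $u(t)\ne u_0$.
\end{proof}

This completes the proof of Theorem \ref{thm:sharp}.

\end{document}
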